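\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{The complete graph is not the hardest graph to sparsify}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge25$, we construct graphs that have no spectral sparsifier
of average degree $d$ with the Ramanujan condition number.
The same construction shows that a sparsifier with $n-1+n/k$ edges may
need condition number $\Omega(k\log k)$, and we prove that
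$O(k\log k\log\log k)$ always suffices. This determines the optimal
quality of ultrasparsifiers up to a factor $\log\log k$.
The first lower bound uses root responses, as does Xu's counterexample
to the Bilu--Linial conjecture.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem setup}
Unless we say otherwise, graphs are finite, simple and connected, have
$n$ vertices, and carry positive edge weights $w_e$. The \emph{degree}
of a vertex counts its edges, without weights. For an edge $e=uv$, put
$\xi_e=\mathbf e_u-\mathbf e_v$. The Laplacian of $G$ is
$L_G=\sum_e w_e\xi_e\xi_e^{\mathsf T}$.
A \emph{$\kappa$-sparsifier} of $G$ is a weighted graph $H$ on the same
vertices such that $E(H)\subseteq E(G)$ and
\[
 L_G\preceq L_H\preceq\kappa L_G .
\]
We call $\kappa$ the condition number. After scaling, a non-bipartite
$d$-regular Ramanujan graph is a sparsifier of the complete graph with
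condition number
\[
 \kappa_d=\frac{d+2\sqrt{d-1}}{d-2\sqrt{d-1}} .
\]
Batson, Spielman and Srivastava \cite{BSS12} proved that every graph
has a $\kappa_d$-sparsifier with at most $\lceil(d-1)(n-1)\rceil$ edges.
This is about twice the number of edges of a Ramanujan graph, and their
comparison raises the following question.

\begin{question}\label{q:ram}
Let $d\ge3$ be an integer and let $\kappa>\kappa_d$. Does every graph
have a $\kappa$-sparsifier of average degree at most $d$?
\end{question}

Chen, Shi and Trevisan \cite{CST} suggested that the complete graph is
the hardest graph to sparsify, which would give a positive answer.

The same issue arises when the average degree tends to $2$. A sparsifier
with at most $n-1+n/k$ edges is called an \emph{ultrasparsifier}.
Spielman and Teng \cite{SpT14} introduced these as preconditioners for
Laplacian systems. Complete graphs have ultrasparsifiers with condition
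number $O(k)$.

\begin{question}\label{q:ultra}
What is the least $U(k)$ such that every graph has a
$U(k)$-sparsifier with at most $n-1+n/k$ edges? Is $U(k)=O(k)$?
\end{question}

To our knowledge, the best previous bounds are $U(k)=\Omega(k)$ and
$U(k)=O(k^2)$.

\subsection{Our contribution}
Our first result answers Question~\ref{q:ram} negatively for every
$d\ge25$. Put
\[
 \kappa_d^*=\frac{d+2\sqrt d}{d-2\sqrt{d-1}}>\kappa_d .
\]

\begin{theorem}\label{thm:ram}
Let $d\ge3$ be real and let $1\le\kappa<\kappa_d^*$. There are
arbitrarily large unweighted regular graphs $G$ with the following
properties.
\begin{enumerate}
\item[(i)] No $\kappa$-sparsifier of $G$ has maximum degree at most $d$.
\item[(ii)] If $d\ge25$, no $\kappa$-sparsifier of $G$ has average degree
at most $d$.
\end{enumerate}
\end{theorem}

Our second result shows that $U(k)$ is not $O(k)$, and determines it up
to a factor $\log\log k$.

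\begin{theorem}\label{thm:ultra}
There are absolute constants $c,C>0$ such that the following hold for
every integer $k\ge16$.
\begin{enumerate}
\item[(i)] There are arbitrarily large unweighted cubic graphs for which
every $\kappa$-sparsifier with at most $n-1+n/k$ edges has
$\kappa\ge c\,k\log k$.
\item[(ii)] Every weighted graph has a
$(Ck\log k\log\log k)$-sparsifier with at most $n-1+n/k$ edges.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:ram} is an analogue of the counterexample of Xu \cite{Xu26}. He eliminates
trees by Schur complements and keeps only their \emph{root responses},
that is, diagonal entries of resolvents at the two ends of the spectral
interval. Convexity makes his estimates independent of the signing.
A triangle creates a small excess over the regular tree, and a final
Schur complement turns the accumulated excess into a contradiction.
We also use root responses and convexity, with edge weights in place of signs. A sparsifier
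could simply delete a triangle, so our excess has a different source:
every edge of our graphs lies in a cut whose edges are far apart.
We sum over all these cuts.

\subsection{Related work}
Srivastava and Trevisan \cite{ST18} showed that average degree $d$ may
force $\kappa\ge1+4/\sqrt d-O(d^{-5/8})$. They asked whether the constant
$4\sqrt2$ in the corresponding upper bound from \cite{BSS12} can be
reduced to $4$. Chen, Shi and Trevisan \cite{CST} weakened the girth
assumption in their argument. These lower bounds do not exceed
$\kappa_d$. In the opposite direction, Ma, Tang, Wang and Zheng
\cite{MTWZ26} showed that for certain average degrees the complete graph
has sparsifiers better than $\kappa_d$.

Kolla, Makarychev, Saberi and Teng \cite{KMST10} obtained
ultrasparsifiers with condition number $k\log n\,(\log\log n)^{O(1)}$.
Jambulapati and Sidford \cite{JS21} obtained $O(k^2)$ for all $k$, and
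$k^{1+o(1)}$ when $k\ge(\log n)^\delta$ for a fixed $\delta>0$.

Several of our tools are known. The covers in Section~\ref{sec:graph}
and their walls are those of Arzhantseva, Guentner and \v Spakula
\cite{AGS12}. The response identities \eqref{eq:aomoto} go back to
Aomoto \cite{Aom91}, and our averaging over irregular degrees is in the
spirit of \cite{AHL02,Hoo05}. For the upper bound, we follow
\cite{KMST10} in adding a few edges to a tree of low stretch. We replace
the tree by a forest with many roots, as in M\k adry's $j$-trees
\cite{Mad10}. To bound its stretch independently of $n$, we combine
density nets \cite{CDG06} with clustering by random shifts
\cite{MPX13,Fil19}.

\subsection{Organization}
Section~\ref{sec:graph} constructs the graphs.
Section~\ref{sec:lemmas} introduces root responses and states the
auxiliary lemmas, from which Section~\ref{sec:main} derives both
theorems. Sections~\ref{sec:walls}--\ref{sec:forest} prove the lemmas.
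Section~\ref{sec:clique} makes the comparison with the complete graph,
and Section~\ref{sec:end} lists what remains open.

\section{The graphs and their construction}\label{sec:graph}
\subsection{The covering graph}
Fix integers $D\ge3$ and $r\ge1$. Let $B$ be a $D$-regular graph of
girth at least $2r+3$, which exists by \cite{ES63}. On the set
$V(B)\times\mathbb F_2^{E(B)}$, join $(u,z)$ to $(v,z+\mathbf e_\beta)$
whenever $\beta=uv$ is an edge of $B$. Let $G=G(D,r)$ be a connected
component of this graph, with unit weights. Since $G$ covers $B$, it is
simple and $D$-regular, and has girth at least $2r+3$.

For $e\in E(G)$, let $N(e)$ be the set of vertices within distance $r$
of an end of $e$. This set induces a tree. A forest of maximum degree
at most $D$ has adjacency norm at most $2\sqrt{D-1}$. Therefore
\begin{equation}\label{eq:local}
 \bigl|\ip f{L_Gf}-D\norm f^2\bigr|\le2\sqrt{D-1}\,\norm f^2
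\end{equation}
whenever $f$ is supported on a set that induces a forest in $G$.

\subsection{The walls}
For $\beta\in E(B)$, the \emph{wall} $W_\beta$ is the set of edges of
$G$ lying over $\beta$. The walls partition $E(G)$. The function
$y_\beta(u,z)=z_\beta$, regarded as taking values in $\{0,1\}\subset\R$,
changes exactly across the edges of $W_\beta$. We can therefore orient
the edges so that
\begin{equation}\label{eq:y}
 \ip{\xi_e}{y_\beta}=1\quad(e\in W_\beta),\qquad
 \ip{\xi_e}{y_\beta}=0\quad(e\notin W_\beta).
\end{equation}

Two distinct edges of one wall are at distance at least $2r+2$. Indeed,
a shortest path between them, extended by both edges, projects to a
non-backtracking walk in $B$ that uses $\beta$ twice. Such a walk has at
least $2r+4$ edges.

\subsection{An example illustrating the mechanism}
This example is not used in the proofs. Let $L_T$ be the Laplacian of
the infinite $d$-regular tree, whose spectrum ends at $d+2\sqrt{d-1}$.
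Fix an edge $e=uv$ and put $t=1/(\sqrt d+1)$. Let $f=(-t)^j/\sqrt d$ at
distance $j$ from $u$ on the side of $u$, and give $f$ the opposite
values on the side of $v$. For $b=d+2\sqrt d$, one checks that
\[
 (bI-L_T)f=\xi_e,\qquad 1+\ip{\xi_e}f=b/d .
\]
Thus the inequality \eqref{eq:wall} below, which the walls impose on a
sparsifier, is tight for a $d$-regular unweighted sparsifier at
$b=d+2\sqrt d$. It fails at the end of the tree spectrum.

\section{Definitions and lemmas for the main proofs}\label{sec:lemmas}
\subsection{Root responses}
Let $H$ be a weighted graph. Write $d_u$ for the degree of $u$,
$x_u=\sum_vw_{uv}$ for its weighted degree, and $\bar x$ for the mean of
the $x_u$. Let $T$ be the universal covering tree of $H$, with the lifted
weights. Its Laplacian $L_T$ is a bounded operator on $\ell^2(T)$.

Let $M$ be $bI-L_T$ or $L_T-aI$, and assume that the spectrum of $M$
lies in $(0,\infty)$. The \emph{root response} at $u$ is
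\[
 g_u=\ip{\mathbf e_u}{M^{-1}\mathbf e_u}>0 .
\]
Here and in $\ip{\xi_e}{M^{-1}\xi_e}$, we use any lift of the vertex or
edge to $T$. Deck transformations show that the choice does not matter.

\begin{proposition}\label{prop:response}
There are numbers $t_e\in(0,1)$, $e\in E(H)$, such that
\begin{equation}\label{eq:aomoto}
 w_{uv}\sqrt{g_ug_v}=\frac{t_{uv}}{1-t_{uv}^2},\qquad
 M_{uu}\,g_u=1+\sum_{v\sim u}\frac{t_{uv}^2}{1-t_{uv}^2}.
\end{equation}
If $M=bI-L_T$, then also
\begin{equation}\label{eq:edge}
 w_e\ip{\xi_e}{M^{-1}\xi_e}\ge\frac{2t_e}{1-t_e}.
\end{equation}
\end{proposition}

\begin{proof}
The block of $M^{-1}$ on an edge $uv$ of $T$ is a positive definite
matrix
$\left(\begin{smallmatrix}g_u&\gamma\\ \gamma&g_v\end{smallmatrix}\right)$.
Its inverse is the Schur complement obtained by eliminating all other
vertices. No component of $T-\{u,v\}$ is adjacent to both $u$ and $v$,
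so this elimination leaves the off-diagonal entry unchanged. Hence
\[
 -\gamma/(g_ug_v-\gamma^2)=M_{uv}=\pm w_{uv}.
\]
Put $t_{uv}=|\gamma|/\sqrt{g_ug_v}$. This gives the first identity, and
$M_{uv}\gamma=-t_{uv}^2/(1-t_{uv}^2)$. The second identity is then
$(MM^{-1})_{uu}=1$. If $M=bI-L_T$, then $M_{uv}>0$ and $\gamma<0$, so
$\ip{\xi_e}{M^{-1}\xi_e}=g_u+g_v-2\gamma\ge2(1+t_e)\sqrt{g_ug_v}$.
This proves \eqref{eq:edge}.
\end{proof}

We also need responses at the spectral parameter zero. Let $F$ be a
weighted graph, possibly disconnected, and let $X$ be a set of vertices
meeting each of its components. Let $\Gamma_{F,X}$ be the inverse of the
principal submatrix of $L_F$ on the complement of $X$, extended by zero.
Its diagonal entry at $v$ is the effective resistance between $v$ and
$X$, where an edge has resistance, or \emph{length}, $1/w_e$.

\subsection{Auxiliary lemmas}
The first lemma is the source of both lower bounds.

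\begin{lemma}\label{lem:wall}
Let $G=G(D,r)$. Let $\omega_e$, $e\in E(G)$, be real numbers such that
$L_\omega=\sum_e\omega_e\xi_e\xi_e^{\mathsf T}\succeq0$. If each $f_e$ is
a real function supported on $N(e)$, then
\[
 \sum_{e\in E(G)}\Bigl(\omega_e+2\omega_e\ip{\xi_e}{f_e}
   +\ip{f_e}{L_\omega f_e}\Bigr)\ge0 .
\]
\end{lemma}

\begin{lemma}\label{lem:transfer}
Let $\kappa\ge1$ and $0<\eta<1/2$, and put $a=1-2\eta$,
$b=\kappa+2\eta$. Let $G=G(D,r)$, with $D$ and $r$ large enough in terms
of $\kappa$ and $\eta$. If $E(H)\subseteq E(G)$ and
$D^{-1}L_G\preceq L_H\preceq\kappa D^{-1}L_G$, then the spectrum of $L_T$
lies in $[a+\eta,b-\eta]$, and
\begin{equation}\label{eq:wall}
 \sum_{e\in E(H)}\Bigl(w_e+w_e^2\ip{\xi_e}{(bI-L_T)^{-1}\xi_e}\Bigr)
 \le\frac{bn}2 .
\end{equation}
\end{lemma}

The next two lemmas treat the two ends of the spectrum. In both, $H$ is
any weighted graph of average degree at most $d$, where $d\ge3$, and the
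spectrum of $L_T$ lies in $(a,b)$ with $a>0$.

\begin{lemma}\label{lem:upper}
If \eqref{eq:wall} holds, then $b\ge(1+2/\sqrt d)\,\bar x$.
\end{lemma}

\begin{lemma}\label{lem:lower}
Assume either that $H$ has maximum degree at most $d$, or that $d\ge25$
and $(\bar x-a)(b-a)\le a^2$. Then $a\le(1-2\sqrt{d-1}/d)\,\bar x$.
\end{lemma}

The last lemma is the main step in the upper bound.

\begin{lemma}\label{lem:forest}
Let $K\ge16$ be an integer, and let $G$ be a weighted graph with $n\ge K$
vertices and $m$ edges. There are a set $X$ of at most $n/K$ vertices
and a spanning forest $F\subseteq G$, with the weights of $G$, such that
each component of $F$ contains exactly one vertex of $X$ and
\[
 \tr(\Gamma_{F,X}L_G)=O(m\log K\log\log K).
\]
\end{lemma}

\subsection{Results used in the upper bound}
We quote three theorems. All implied constants are absolute.
\begin{enumerate}
\item[(A)] Every weighted graph has a $9$-sparsifier with at most $4n$
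edges \cite{BSS12}.
\item[(B)] Let $\sum_iv_iv_i^{\mathsf T}\preceq I$ and
$\sum_i\norm{v_i}^2\le\tau$, where $\tau\ge1$. There are $s_i\ge0$, of
which $O(\tau)$ are nonzero, with
$\norm{\sum_i(s_i-1)v_iv_i^{\mathsf T}}\le1/2$. This is the row selection
theorem of Cohen, Nelson and Woodruff \cite{CNW16}.
\item[(C)] Let $G$ have $m$ edges, of lengths $1/w_e$, and at most $K$
vertices, where $K\ge16$. Suppose that all vertices lie within distance
$R$ of a vertex $s$. Then $G$ has a spanning tree $S$ such that
\[
 \sum_{uv\in E(G)}w_{uv}\dist_S(u,v)=O(m\log K\log\log K),
 \qquad \max_v\dist_S(s,v)=O(R).
\]
These are the stretch and radius bounds for the petal decomposition of
Abraham and Neiman \cite{AN19}.
\end{enumerate}

\section{Proofs of Theorems~\ref{thm:ram} and~\ref{thm:ultra}}
\label{sec:main}

We begin with an outline. For Theorem~\ref{thm:ram}, we compare both
ends of the spectrum with the mean weighted degree $\bar x$. The lower
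end behaves as in a regular tree, while the walls push the upper end
outwards. For Theorem~\ref{thm:ultra}(i), an ultrasparsifier consists of
trees attached to $O(n/k)$ vertices. A typical vertex lies $\log k$
levels deep, its response grows with each level, and the walls convert
the sum of the responses into a lower bound for $\kappa/k$.
Part (ii) goes in the reverse direction: a forest with small responses
needs only a few extra edges.

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Choose $\eta$ so small that $a=1-2\eta$ and $b=\kappa+2\eta$ satisfy
$a>0$ and $b/a<\kappa_d^*$. Take $G$ as in Lemma~\ref{lem:transfer}. It
can be made arbitrarily large by increasing $r$. Suppose that $G$ has a
$\kappa$-sparsifier of the kind excluded in (i) or (ii). Divide its
weights by $D$ and call the result $H$.
Lemmas~\ref{lem:transfer} and~\ref{lem:upper} give
\begin{equation}\label{eq:contra}
 \bar x\le\frac b{1+2/\sqrt d}<\frac a{1-2\sqrt{d-1}/d}.
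\end{equation}
In case (i), this contradicts Lemma~\ref{lem:lower}. In case (ii), we
have $2\sqrt{d-1}/d<2/\sqrt d\le2/5$, so $\bar x<5a/3$ and $b<7a/3$.
Thus $(\bar x-a)(b-a)<8a^2/9$, and Lemma~\ref{lem:lower} again
contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ultra}(i)]
Let $G=G(3,r)$ with $r\ge k$, so that $n\ge k$. Let $H$ be a
$\kappa$-sparsifier with at most $n-1+n/k$ edges. It is connected, and
its weights are at most $3\kappa$. If $H_0$ denotes $H$ with unit
weights, then $L_G\preceq3\kappa L_{H_0}$.

\emph{Choosing the roots.}
Fix a rooted spanning tree of $H$. Mark its root and the ends of the at
most $n/k$ edges of $H$ outside it. Mark at most $n/k$ further vertices
whose removal leaves subtrees with at most $k$ vertices. To find them,
repeatedly mark a lowest vertex whose subtree has more than $k$ vertices,
and discard that subtree. Let $X$ be the closure of the marked set under
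lowest common ancestors. Then $|X|\le2(3n/k+1)\le8n/k$. Each component
of $H-X$ is a tree with at most $k$ vertices. It is joined to $X$ by one
edge going up and at most one edge going down.

Put $\Gamma=\Gamma_{H_0,X}$ and consider a vertex $v\notin X$. If its
component has one edge to $X$, then $\Gamma_{vv}=\dist_{H_0}(v,X)$.
Otherwise, let $v$ be at distance $p$ from the path that joins $X$ to
$X$ through the component. If the nearest point divides this path into
lengths $i$ and $j$, then $\Gamma_{vv}=p+ij/(i+j)$. In both cases
$\Gamma_{vv}\ge\frac12\dist_G(v,X)$. At most $3\cdot2^j|X|$ vertices lie
within distance $j$ of $X$, and this is at most $n/2$ when
$2^j\le k/48$. Hence
\begin{equation}\label{eq:depth}
 \tr\Gamma\ge\frac n4\log_2\frac k{48}.
\end{equation}

\emph{Using the walls.}
Put $f_e=-\Gamma\xi_e$ for $e\in E(H)$, and $f_e=0$ for the other edges.
Each $f_e$ is supported on at most one component of $H-X$, which
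contains an end of $e$. It is therefore supported on $N(e)$. Since
$\Gamma L_{H_0}\Gamma=\Gamma$, we have
$\ip{f_e}{L_{H_0}f_e}=-\ip{\xi_e}{f_e}$, and
\[
 -\sum_e\ip{\xi_e}{f_e}=\tr(\Gamma L_{H_0})=n-|X|,\qquad
 \sum_e\norm{f_e}^2=\tr\Gamma .
\]
Apply Lemma~\ref{lem:wall} to $L_\omega=3\kappa L_{H_0}-L_G$. Using
\eqref{eq:local} and $3-2\sqrt2>1/6$, we obtain
\[
 3\kappa\bigl(|E(H)|-n+|X|\bigr)
 \ge\frac{3n}2-2(n-|X|)+\sum_e\ip{f_e}{L_Gf_e}
 \ge\frac{\tr\Gamma}6-\frac n2 .
\]
The left side is at most $27\kappa n/k$. By \eqref{eq:depth},
\[
 \kappa\ge\frac k{27}\Bigl(\frac1{24}\log_2\frac k{48}-\frac12\Bigr).
\]
This proves the claim for large $k$. For bounded $k$, it follows from
$\kappa\ge1$ after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ultra}(ii)]
By (A), at the cost of a factor $9$, we may assume that $G$ has
$m\le4n$ edges. Let $K=C_0k$, where $C_0$ is a large absolute integer,
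and put $\mu=K\log K\log\log K$.

If $n<K$, take the tree $S$ from (C), with the weights of $G$. Then
$L_S\preceq L_G\preceq\tr(L_S^+L_G)L_S$, where ${}^+$ denotes the
pseudoinverse. The trace is the sum in (C), so it is $O(\mu)$, as
required.

If $n\ge K$, take $X$ and $F$ from Lemma~\ref{lem:forest}, and put
$Q=\mu L_F+L_G$. Then $L_G\preceq Q\preceq(\mu+1)L_G$. Choose a
$Q$-orthonormal basis of the functions vanishing on $X$. Extend it by
$|X|-1$ vectors to a $Q$-orthonormal basis of all functions modulo
constants. Each added vector $f$ has $\ip f{L_Gf}\le1$, and
$Q\succeq\mu L_F$. Computing the trace in this basis gives
\[
 \tr(Q^+L_G)\le|X|+\mu^{-1}\tr(\Gamma_{F,X}L_G)=O(n/K).
\]
Apply (B) to the vectors $\sqrt{w_e}\,(Q^+)^{1/2}\xi_e$. It gives the
Laplacian $L'$ of a reweighted set of $O(n/K)$ edges of $G$ such that
$-Q/2\preceq L'-L_G\preceq Q/2$. Consequently,
\[
 L_G\preceq Q\preceq2(\mu L_F+L')\preceq3Q\preceq3(\mu+1)L_G .
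\]
The middle matrix is the Laplacian of a reweighted subgraph with at most
$n-1+O(n/K)$ edges. This is at most $n-1+n/k$ when $C_0$ is large enough.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:wall} and~\ref{lem:transfer}}
\label{sec:walls}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
Fix a wall $W_\beta$. By \eqref{eq:y},
$L_\omega y_\beta=\sum_{e\in W_\beta}\omega_e\xi_e$. For distinct
$e,e'\in W_\beta$, the sets $N(e)$ and $N(e')$ are disjoint and no edge
joins them. Hence $\ip{\xi_{e'}}{f_e}=0$ and
$\ip{f_{e'}}{L_\omega f_e}=0$. For $f=y_\beta+\sum_{e\in W_\beta}f_e$,
it follows that
\[
 0\le\ip f{L_\omega f}=\sum_{e\in W_\beta}
 \Bigl(\omega_e+2\omega_e\ip{\xi_e}{f_e}+\ip{f_e}{L_\omega f_e}\Bigr).
\]
Now sum over the walls.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Put $\mathcal I=[1-\eta,\kappa+\eta]=[a+\eta,b-\eta]$. Choose
$\zeta\in(0,1]$ with $b\kappa^2\zeta^2\le\eta/2$, and a polynomial $P$
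with $|P(x)-1/(b-x)|\le\zeta$ on $\mathcal I$. We assume that
\[
 D\ge16\kappa^2/\eta^2,\qquad r\ge\max\{\deg P,\,2\kappa/\eta\}.
\]
The diagonal entries of the Laplacians give $1\le x_u\le\kappa$.
By \eqref{eq:local}, if $f$ is supported on a set inducing a forest in
$G$, then
\begin{equation}\label{eq:ball}
 (1-\eta/2)\norm f^2\le\ip f{L_Hf}\le\kappa D^{-1}\ip f{L_Gf}
 \le(\kappa+\eta/2)\norm f^2 .
\end{equation}

\emph{The spectrum.}
Root $T$ and let $f$ be finitely supported on $T$. For $0\le i<r$, let
$E_i$ consist of the edges joining depths $j$ and $j+1$ with
$j\equiv i\pmod r$. Since $x_u\le\kappa$, some $i$ satisfies
\[
 2\sum_{uv\in E_i}w_{uv}|f_uf_v|\le\frac\kappa r\norm f^2
 \le\frac\eta2\norm f^2 .
\]
Each component of $T-E_i$ has diameter at most $2r-2$. By the girth
bound, it projects isomorphically onto an induced subtree of $G$. Thus
\eqref{eq:ball} applies to the restriction of $f$ to each component.
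Adding these inequalities and the terms from $E_i$ gives
$(1-\eta)\norm f^2\le\ip f{L_Tf}\le(\kappa+\eta)\norm f^2$.
So the spectrum of $L_T$ lies in $\mathcal I$.

\emph{The inequality \eqref{eq:wall}.}
Put $w_e=0$ for $e\notin E(H)$. Apply Lemma~\ref{lem:wall} with
$\omega_e=\kappa/D-w_e$ and $f_e=w_eP(L_H)\xi_e$. By \eqref{eq:ball},
$\ip{f_e}{L_\omega f_e}\le\ip{f_e}{(bI-L_H)f_e}$. Writing
$q(x)=2P(x)-(b-x)P(x)^2$, we obtain
\begin{equation}\label{eq:poly}
 \sum_{e\in E(H)}\Bigl(w_e+w_e^2\ip{\xi_e}{q(L_H)\xi_e}\Bigr)
 \le\frac{\kappa n}2
 +\frac{2\kappa}D\sum_{e\in E(H)}w_e\ip{\xi_e}{P(L_H)\xi_e}.
\end{equation}
Both polynomials have degree at most $2r+1$. A walk of at most this
length between ends of $e$, together with $e$, contains no cycle. It
therefore lifts to a walk between the corresponding ends of a lift of
$e$, and we may replace $L_H$ by $L_T$ in \eqref{eq:poly}.

On $\mathcal I$ we have $|P|\le\eta^{-1}+1$ and
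\[
 \frac1{b-x}-q(x)=(b-x)\Bigl(P(x)-\frac1{b-x}\Bigr)^2\le b\zeta^2 .
\]
Also $\norm{\xi_e}^2=2$, $w_e\le\kappa$ and $\sum_ew_e\le\kappa n/2$.
The left side of \eqref{eq:wall} is therefore at most
\[
 \frac{\kappa n}2+b\kappa^2\zeta^2n+\frac{2\kappa^2(\eta^{-1}+1)}D\,n
 \le\frac{\kappa n}2+\eta n=\frac{bn}2 . \qedhere
\]
\end{proof}

\section{Proofs of Lemmas~\ref{lem:upper} and~\ref{lem:lower}}

We first remove the unknown responses from
Proposition~\ref{prop:response}. For either choice of $M$, put
\[
 p_{uv}=\frac{w_{uv}}{x_u},\qquad
 \sigma_{uv}=\frac{t_{uv}}{1-t_{uv}^2},\qquad
 \phi_{uv}=\frac{t_{uv}^2}{1-t_{uv}^2},
\]
and, with sums over the neighbours $v$ of $u$,
\[
 J_u=\log\Bigl(1+\sum_v\phi_{uv}\Bigr)
     +\sum_vp_{uv}\log\frac{p_{uv}}{\sigma_{uv}} .
\]
The weights are symmetric, so the first identity in \eqref{eq:aomoto}
gives
\[
 \sum_ux_u\log g_u=\sum_u\sum_vw_{uv}\log\sqrt{g_ug_v}
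 =\sum_u\sum_vw_{uv}\log\frac{\sigma_{uv}}{w_{uv}} .
\]
Combining this with the second identity, we find
\begin{equation}\label{eq:log}
 \sum_ux_u\log\frac{M_{uu}}{x_u}=\sum_ux_uJ_u .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Take $M=bI-L_T$, and put $t_0=1/(\sqrt d+1)$ and $\theta=(1-t_0)/2$.

\emph{An inequality at one vertex.}
Concavity of the logarithm, with weights $1-\theta$ and
$\theta p_{uv}$, gives
\[
 \log\Bigl(1+\sum_v\phi_{uv}\Bigr)\ge-(1-\theta)\log(1-\theta)
 +\theta\sum_vp_{uv}\log\frac{\phi_{uv}}{\theta p_{uv}} .
\]
Since $\sum_vp_{uv}\log p_{uv}\ge-\log d_u$, it follows that
\[
 J_u+\theta\sum_vp_{uv}\frac{2t_{uv}}{1-t_{uv}}
 \ge-\theta\log\theta-(1-\theta)\log(1-\theta)-(1-\theta)\log d_u
 +\sum_vp_{uv}\Psi(t_{uv}),
\]
where
\[
 \Psi(t)=-t_0\log t+(1-\theta)\log(1-t^2)+\frac{2\theta t}{1-t},
 \qquad
 \Psi'(t)=\frac{(t-t_0)(1+t^2)}{t(1+t)(1-t)^2}.
\]
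Thus $\Psi$ has its minimum on $(0,1)$ at $t_0$. Substituting
$t_0=2\theta/\sqrt d$ and $1-t_0^2=4\theta(1-\theta)$, we get
\begin{equation}\label{eq:vertex}
 J_u+\theta\sum_vp_{uv}\frac{2t_{uv}}{1-t_{uv}}
 \ge h(2/\sqrt d)-(1-\theta)\log\frac{d_u}d,
 \qquad h(z):=\log z+\theta z .
\end{equation}

\emph{Summing over the vertices.}
By \eqref{eq:edge} and \eqref{eq:wall},
\[
 \sum_ux_u\sum_vp_{uv}\frac{2t_{uv}}{1-t_{uv}}\le n(b-\bar x).
\]
Jensen's inequality with weights $x_u/(n\bar x)$, together with
$\sum_ud_u\le dn$, gives
\[
 \sum_ux_u\log(d_u/d)\le\sum_ux_u\log(x_u/\bar x).
\]
Multiply \eqref{eq:vertex} by $x_u$, sum over $u$, and use
\eqref{eq:log} and the last two inequalities. The result is
\[
 \frac1n\sum_u\bigl(x_u\log(b-x_u)-\theta x_u\log x_u\bigr)
 -(1-\theta)\bar x\log\bar x+\theta(b-\bar x)\ge\bar x\,h(2/\sqrt d).
\]
The function $x\log(b-x)-\theta x\log x$ is concave on $(0,b)$, so the
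left side is at most $\bar x\,h\bigl((b-\bar x)/\bar x\bigr)$. As $h$ is
increasing, $(b-\bar x)/\bar x\ge2/\sqrt d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Take $M=L_T-aI$, and note that $a<x_u<b$. Define $\lambda(1)=0$ and
$\lambda(j)=\log\bigl(j/(2\sqrt{j-1})\bigr)$ for real $j\ge2$. We must
show that $\log(1-a/\bar x)\ge-\lambda(d)$.

\emph{An inequality at one vertex.}
Write $j=d_u$ and $\Phi=\sum_v\phi_{uv}$. Since
$\sigma_{uv}^2=\phi_{uv}(1+\phi_{uv})$, the Jensen and Cauchy--Schwarz
inequalities give
\[
 J_u\ge\log\frac{1+\Phi}{\sum_v\sigma_{uv}}
 \ge\log\frac{1+\Phi}{\sqrt{\Phi(j+\Phi)}}\ge-\lambda(j).
\]
The last step is clear for $j=1$. For $j\ge2$, it follows from
$j^2(1+\Phi)^2-4(j-1)\Phi(j+\Phi)=(j-(j-2)\Phi)^2$.

\emph{The variation of the weighted degrees.}
Let $\nu=\frac1n\sum_u(x_u-\bar x)^2$ and $z_u=(1-a/x_u)/(1-a/\bar x)$.
Then
\[
 z_u-1=\frac{a(x_u-\bar x)}{x_u(\bar x-a)},\qquad
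 \sum_ux_u(z_u-1)=0,\qquad
 x_u\max\{1,z_u\}\le\frac{\bar x(b-a)}{\bar x-a}.
\]
For $z>0$ we have $\log z\le z-1-(z-1)^2/(2\max\{1,z\})$. Applying this
to each $z_u$, and using \eqref{eq:log}, we obtain
\begin{equation}\label{eq:var}
 \bar x\log\Bigl(1-\frac a{\bar x}\Bigr)
 -\frac{a^2\nu}{2\bar x(\bar x-a)(b-a)}
 \ge\frac1n\sum_ux_u\log\Bigl(1-\frac a{x_u}\Bigr)
 \ge-\frac1n\sum_ux_u\lambda(d_u).
\end{equation}
If all $d_u\le d$, this proves the lemma, because $\lambda$ is
nondecreasing.

\emph{The variation of the degrees.}
Now let $d\ge25$. We claim that every integer $j\ge1$ satisfies
\begin{equation}\label{eq:tangent}
 \lambda(j)\le\lambda(d)+\frac{d-2}{d-1}\bigl(\sqrt{j/d}-1\bigr).
\end{equation}
The function $y\mapsto\lambda(y^2)$ has second derivative
$(y^2+1)/(y^2-1)^2-2/y^2$, which is negative for $y^2\ge5$. The right
side of \eqref{eq:tangent} is its tangent at $y=\sqrt d$, so the claim
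holds for $j\ge5$. For $j\le4$, the right side is at least
\[
 \log(\sqrt d/2)-1+\sqrt{j/d}\ge\log(5/2)-1+\sqrt j/5 .
\]
This exceeds $0.11$ for $j\le3$ and $0.31$ for $j=4$. On the other hand,
$\lambda(j)<0.06$ for $j\le3$, and $\lambda(4)<0.15$. This proves
\eqref{eq:tangent}.

By the Cauchy--Schwarz inequality,
$\frac1n\sum_ux_u\sqrt{d_u/d}\le\sqrt{\bar x^2+\nu}
\le\bar x+\nu/(2\bar x)$. Hence \eqref{eq:tangent} gives
\[
 \frac1n\sum_ux_u\lambda(d_u)\le\bar x\lambda(d)+\frac\nu{2\bar x}.
\]
Insert this in \eqref{eq:var}. Since $(\bar x-a)(b-a)\le a^2$, the terms
containing $\nu$ can be dropped, and the lemma follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:forest}}\label{sec:forest}

Give each edge the length $\ell_e=1/w_e$. For $F$ and $X$ as in the
lemma, identifying the vertices of $X$ turns $F$ into a tree, and
$\ip{\xi_e}{\Gamma_{F,X}\xi_e}$ is the distance between the ends of $e$
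in that tree. Call this distance divided by $\ell_e$ the \emph{stretch}
of $e$. The trace in the lemma is the total stretch. We bound it by
applying (C) only to clusters with fewer than $K$ vertices.

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
\emph{Choosing the roots.}
For each vertex $v$, take the smallest closed ball about $v$ containing
at least $K$ vertices. Examine these balls in order of increasing radius,
and keep each one that is disjoint from those already kept. Let $X$ be
the set of centres of the kept balls, so that $|X|\le n/K$. Put
$\rho(v)=\dist_G(v,X)$. Every ball meets a kept ball of no larger
radius, so $\rho(v)$ is at most twice the radius of the ball about $v$.
Therefore
\begin{equation}\label{eq:small}
 \bigl|\{u:\dist_G(u,v)<\rho(v)/2\}\bigr|\le K-1
 \qquad\text{for every }v.
\end{equation}

\emph{Layers and clusters.}
Choose $\upsilon$ uniformly in $[0,1)$. For $j\in\mathbb Z$, put
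\[
 R_j=(5/4)^{j+\upsilon},\qquad \Delta_j=R_j/4,\qquad
 A_j=\{v:R_j<\rho(v)\le R_{j+1}\}.
\]
For $v\notin X$, let $\pi(v)$ be the next vertex on a shortest path from
$v$ to $X$. Call $s\in A_j$ a \emph{source} if $\pi(s)\notin A_j$. Write
$\dist_j$ for the distance in $G[A_j]$. By following $\pi$, each
$v\in A_j$ reaches a source at $\dist_j$-distance less than $\Delta_j$.

Independently for each source $s\in A_j$, choose a shift
$\delta_s\in[0,\Delta_j]$ with
$\mathbb P(\delta_s\ge x)=(K^{1-x/\Delta_j}-1)/(K-1)$. Its density at
$x\in[0,\Delta_j]$ is
\begin{equation}\label{eq:density}
 \frac{\log K}{\Delta_j}
 \Bigl(\mathbb P(\delta_s\ge x)+\frac1{K-1}\Bigr).
\end{equation}
Assign each $v\in A_j$ to the source $s\in A_j$ maximizing
$\delta_s-\dist_j(s,v)$. Almost surely there are no ties. If $v$ is
assigned to $s$, then so is every vertex on a shortest path from $s$ to
$v$ in $G[A_j]$, and $\dist_j(s,v)<2\Delta_j=R_j/2$. Thus each cluster
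is connected and has radius less than $2\Delta_j$ about its source.
By \eqref{eq:small}, each cluster has fewer than $K$ vertices, and each
vertex has at most $K-1$ sources to which it could be assigned.

Suppose that an edge $e=uv$ of $G[A_j]$ joins two different clusters.
By the triangle inequality, the winning source at $u$ beats another
source there by at most $2\ell_e$. Fix a possible source $s$ for $u$,
and condition on all other shifts. Then $s$ wins at $u$ when $\delta_s$
exceeds a certain threshold $x_0$. By \eqref{eq:density},
\[
 \mathbb P(x_0\le\delta_s\le x_0+2\ell_e)
 \le\frac{2\ell_e\log K}{\Delta_j}
 \Bigl(\mathbb P(\delta_s\ge x_0)+\frac1{K-1}\Bigr).
\]
Average over the other shifts and sum over the possible sources. The
probabilities of winning add up to one, so, given $\upsilon$,
\begin{equation}\label{eq:cut}
 \mathbb P(e\text{ joins two clusters})
 \le\frac{4\ell_e\log K}{\Delta_j}\le\frac{20\,\ell_e\log K}{\rho(u)} .
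\end{equation}

\emph{The forest.}
In the subgraph induced by each cluster, take the spanning tree from
(C), rooted at the source $s$, and add the edge $s\pi(s)$. This edge
leads to a lower layer or to $X$. The union $F$ is therefore a spanning
forest with exactly one vertex of $X$ in each component. The path in $F$
from $v\in A_j$ to $X$ meets at most one cluster in each layer $A_i$ with
$i\le j$. Its length in that cluster, including the exit edge, is
$O(R_i)$. Summing a geometric series gives
\begin{equation}\label{eq:radius}
 \dist_F(v,X)=O(\rho(v)).
\end{equation}

\emph{The total stretch.}
By (C), the edges inside clusters have total stretch
$O(m\log K\log\log K)$. Consider any edge $e=uv$, with
$\rho(u)\le\rho(v)\le\rho(u)+\ell_e$. By \eqref{eq:radius}, its stretch
is always $O(1+\rho(u)/\ell_e)$. This is $O(1)$ if $\ell_e\ge\rho(u)$.
Otherwise, its ends lie in different layers with probability at most
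\[
 \frac{\log(\rho(v)/\rho(u))}{\log(5/4)}\le\frac{5\ell_e}{\rho(u)} .
\]
Together with \eqref{eq:cut}, this shows that $e$ lies in no cluster with
probability $O(\ell_e\log K/\rho(u))$. The edges outside clusters thus
have expected total stretch $O(m\log K)$. Some outcome of the random
choices proves the lemma.
\end{proof}

\section{Why the complete graph is easier}\label{sec:clique}

We record the standard constructions showing that complete graphs escape
both lower bounds.

\begin{proposition}
For each integer $d\ge3$ and each $\kappa>\kappa_d$, the complete graph
$K_n$ has a $d$-regular $\kappa$-sparsifier for all large even $n$. For
each $k\ge16$ and all large $n$, it has an $O(k)$-sparsifier with at most
$n-1+n/k$ edges.
\end{proposition}

\begin{proof}
By Friedman's theorem \cite{Fri08}, there are $d$-regular graphs whose
adjacency eigenvalues other than $d$ have absolute value at most
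$2\sqrt{d-1}+o(1)$. This gives the first assertion.

For the second, take a cubic expander on $h$ vertices, where
$n/(2k)\le h\le n/k$, and give its edges weight $k$. Attach the remaining
vertices to it by pendant edges of weight $1$, at most $2k$ at each
vertex. The resulting graph $H$ has $n+h/2$ edges, and
$\norm{L_H}\le10k$. If $\bar f$ is the mean of a function $f$ on the
expander, then
\[
 \sum_v(f_v-\bar f)^2\le2\sum_{uv\text{ pendant}}(f_u-f_v)^2
 +(4k+1)\sum_{u\text{ in the expander}}(f_u-\bar f)^2
 =O(\ip f{L_Hf}).
\]
Thus the nonzero eigenvalues of $L_H$ lie between an absolute positive
constant and $10k$.
\end{proof}

\section{Conclusion}\label{sec:end}

Some graphs are strictly harder to sparsify than the complete graph, at
every integer average degree $d\ge25$ and also near average degree $2$.
In the second regime the loss is a factor of order $\log k$, up to
$\log\log k$.

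In the first regime the loss is small:
$\kappa_d^*-\kappa_d\sim d^{-3/2}$, which amounts to about $n/4$ extra
edges for large $d$. In particular, Theorem~\ref{thm:ram} does not
address the question of \cite{ST18} about the coefficient of
$1/\sqrt d$. We also do not know whether $\kappa_d^*$ is the true worst
case, or whether Theorem~\ref{thm:ram}(ii) holds for $3\le d<25$.

The factor $\log\log k$ in Theorem~\ref{thm:ultra} enters only through
(C). If the stretch bound there holds with $O(m\log K)$, with the same
radius bound, then our proof gives $U(k)=\Theta(k\log k)$.

\medskip
\noindent\textbf{Statement on the use of AI.}
This paper was written by an AI system. Its proofs have not been checked
by a human referee or a proof assistant.

\begin{thebibliography}{99}
\bibitem{AN19} I. Abraham and O. Neiman, Using petal-decompositions to
build a low stretch spanning tree, \emph{SIAM J. Comput.} 48 (2019),
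227--248.
\bibitem{AHL02} N. Alon, S. Hoory and N. Linial, The Moore bound for
irregular graphs, \emph{Graphs Combin.} 18 (2002), 53--57.
\bibitem{Aom91} K. Aomoto, Point spectrum on a quasi homogeneous tree,
\emph{Pacific J. Math.} 147 (1991), 231--242.
\bibitem{AGS12} G. Arzhantseva, E. Guentner and J. \v Spakula, Coarse
non-amenability and coarse embeddings, \emph{Geom. Funct. Anal.} 22
(2012), 22--36.
\bibitem{BSS12} J. Batson, D. A. Spielman and N. Srivastava,
Twice-Ramanujan sparsifiers, \emph{SIAM J. Comput.} 41 (2012),
1704--1721.
\bibitem{CDG06} T.-H. H. Chan, M. Dinitz and A. Gupta, Spanners with
slack, \emph{ESA} 2006.
\bibitem{CST} A. Chen, J. Shi and L. Trevisan, Cut sparsification of the
clique beyond the Ramanujan bound: a separation of cut versus spectral
sparsification, arXiv:2008.05648.
\bibitem{CNW16} M. B. Cohen, J. Nelson and D. P. Woodruff, Optimal
approximate matrix product in terms of stable rank, \emph{ICALP} 2016.
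\bibitem{ES63} P. Erd\H os and H. Sachs, Regul\"are Graphen gegebener
Taillenweite mit minimaler Knotenzahl, \emph{Wiss. Z. Univ. Halle} 12
(1963), 251--257.
\bibitem{Fil19} A. Filtser, On strong diameter padded decompositions,
\emph{APPROX/RANDOM} 2019.
\bibitem{Fri08} J. Friedman, A proof of Alon's second eigenvalue
conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{Hoo05} S. Hoory, A lower bound on the spectral radius of the
universal cover of a graph, \emph{J. Combin. Theory Ser. B} 93 (2005),
33--43.
\bibitem{JS21} A. Jambulapati and A. Sidford, Ultrasparse
ultrasparsifiers and faster Laplacian system solvers, \emph{SODA} 2021;
arXiv:2011.08806.
\bibitem{KMST10} A. Kolla, Y. Makarychev, A. Saberi and S.-H. Teng,
Subgraph sparsification and nearly optimal ultrasparsifiers,
\emph{STOC} 2010.
\bibitem{MTWZ26} J. Ma, Q. Tang, Y. Wang and Z. Zheng, On Spielman's
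Laplacian eigenratio conjecture and related problems, arXiv:2604.17907.
\bibitem{Mad10} A. M\k adry, Fast approximation algorithms for cut-based
problems in undirected graphs, \emph{FOCS} 2010.
\bibitem{MPX13} G. L. Miller, R. Peng and S. C. Xu, Parallel graph
decompositions using random shifts, \emph{SPAA} 2013.
\bibitem{SpT14} D. A. Spielman and S.-H. Teng, Nearly linear time
algorithms for preconditioning and solving symmetric, diagonally dominant
linear systems, \emph{SIAM J. Matrix Anal. Appl.} 35 (2014), 835--885.
\bibitem{ST18} N. Srivastava and L. Trevisan, An Alon--Boppana type bound
for weighted graphs and lowerbounds for spectral sparsification,
\emph{SODA} 2018; arXiv:1707.06364.
\bibitem{Xu26} Z. Xu, A $3$-regular counterexample to the Bilu--Linial
signing conjecture, arXiv:2609.15591.
\end{thebibliography}
\end{document}
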